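\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hcentering,vcentering,total={5.9in,8.4in}]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\NS}{\mathbb{S}}
\newcommand{\CS}{\mathcal{C}}
\newcommand{\FC}{F\mathcal{C}}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\FCont}{\operatorname{FCont}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\CFr}{\operatorname{CFr}}
\newcommand{\Maps}{\operatorname{Maps}}
\newcommand{\rel}{\operatorname{rel}}
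\newcommand{\tb}{\operatorname{tb}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\flux}{\operatorname{flux}}

\title[Contact structures with large Hopf invariant]{A complete $h$-principle for contact structures with large Hopf invariant on closed $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, on every closed oriented $3$-manifold, the contact structures with torsion Euler class and sufficiently large Hopf invariant satisfy the $h$-principle in all degrees, with no overtwisted disk fixed. In particular, every closed oriented $3$-manifold carries infinitely many contact structures whose contactomorphism group is weakly equivalent to the formal one. The result holds relative to a Legendrian link, with a bound that depends only on the smooth type of the link. For these contact structures we deduce a complete $h$-principle for Legendrian links, and two conjectures of Farias, Fern\'andez, Presas and S\'anchez-Arellano.
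\end{abstract}

\maketitle

\section{Introduction}

By Eliashberg's theorem \cite{El89}, each homotopy class of plane fields on a closed oriented $3$-manifold contains exactly one isotopy class of overtwisted contact structures. The theorem applies to a family only when its members share an overtwisted disk. The $h$-principles for contactomorphisms and Legendrians that Dymara \cite{Dy} and Cardona--Presas \cite{CP} derived from it inherit this restriction. It cannot simply be dropped, because Chekanov and Vogel \cite{Vo} found an overtwisted $3$-sphere with non-isotopic overtwisted disks. Thus the homotopy type of the space of overtwisted contact structures, and that of their contactomorphism groups \cite[Problem 31]{EN}, is a separate problem. Fern\'andez \cite{Fe} solved it when the Euler class violates the Bennequin--Eliashberg inequality on a closed surface. Such an Euler class is never torsion, so this does not occur on a rational homology sphere. Farias, Fern\'andez, Presas and S\'anchez-Arellano \cite{FFPS} treated $1$-parameter families of convex disks in arbitrary closed overtwisted manifolds, and conjectured that their results extend to all families.

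In this article we treat torsion Euler classes, on every closed oriented $3$-manifold and for families of every dimension.

\subsection{Main result}

Let $M$ be a closed connected oriented $3$-manifold with a fixed oriented framing. Plane fields are cooriented and contact structures are positive. A plane field $\xi$ has a Gauss map $g\colon M\to\NS^2$. Let $\omega$ be the round area form of total area $1$. If the Euler class of $\xi$ is torsion, then $g^*\omega=dA$ for some $A$, and the \emph{Hopf invariant} of $\xi$ is
\[
h(\xi)=\int_M A\wedge dA .
\]
Up to an additive constant it equals $-d_3(\xi)$. If $\xi_k$ is the overtwisted structure on $\NS^3$ with Hopf invariant $k$, as in \cite{FFPS}, then $h(\xi\#\xi_k)=h(\xi)+k$.

Given a germ of contact structure along a compact set $K\subseteq M$, we write $\CS(M,\rel K)\subseteq\FC(M,\rel K)$ for the spaces of contact structures and of plane fields with this germ. The subscript ${>}C$ selects the components with torsion Euler class and $h>C$.

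\begin{theorem}\label{thm:main}
Let $K\subseteq M$ be a link, possibly empty. There is a constant $C=C(M,K)$ such that, for every germ of contact structure along $K$ that makes $K$ Legendrian, the inclusion
\[
\CS_{>C}(M,\rel K)\hookrightarrow \FC_{>C}(M,\rel K)
\]
is a weak homotopy equivalence. In particular, $\CS_{>C}(M)\hookrightarrow\FC_{>C}(M)$ is a weak homotopy equivalence for $C=C(M,\emptyset)$.
\end{theorem}

The constant is the same for all homotopy groups, and it does not depend on the classical invariants of $K$. We write $C(M)=C(M,\emptyset)$, and take $C(M,K)\geq C(M)$.

For the proof we fix a triangulation, make its $1$-skeleton Legendrian in families, and foliate the complement by triangles and squares. If many of these disks have an overtwisted disk nearby, or a bypass along an edge, we select such objects coherently over the parameter space. We then conclude by Eliashberg's theorem or by induction on the twisting of the edges. The main work is to show that in the remaining case the Hopf invariant is bounded above (Theorem \ref{thm:bound}), even though the structure may be overtwisted. The source of this bound is a positivity property: in a thin slab around an arbitrary disk, the curves of positive and negative tangencies link with a definite sign (Lemma \ref{lem:thin}).

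\begin{remark}
Theorem \ref{thm:bound} is a one-sided analogue of the theorem of Colin--Giroux--Honda \cite{CGH} that tight contact structures lie in finitely many homotopy classes. Legendrian triangulations, the removal of bypasses along edges, and the grouping of dividing curves into ruled bands come from their work. The use of many parallel overtwisted surfaces as a source of flexibility is due to Fern\'andez \cite{Fe}. Lemma \ref{lem:thin} is an integrated form of Giroux's crossing lemma \cite{Gi00}, and its sign agrees with Huang's computation for a bypass triangle \cite{Hu}.
\end{remark}

\subsection{Contactomorphisms and overtwisted disks}

Let $\FCont(M,\xi)$ be the group of formal contactomorphisms, $\Emb_{\mathrm{OT}}(\D^2,(M,\xi))$ the space of embeddings of the standard overtwisted disk, and $\CFr(M,\xi)$ the bundle of oriented frames of $\xi$.

\begin{corollary}\label{cor:cont}
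Let $\xi$ be a contact structure with torsion Euler class and $h(\xi)>C(M)$. Then the inclusion $\Cont(M,\xi)\hookrightarrow\FCont(M,\xi)$ and the evaluation map $\Emb_{\mathrm{OT}}(\D^2,(M,\xi))\to\CFr(M,\xi)$ are weak homotopy equivalences.
\end{corollary}

\begin{corollary}\label{cor:hyp}
If moreover $M$ is a hyperbolic integral homology sphere, then the group of smoothly trivial contactomorphisms of $(M,\xi)$ is weakly equivalent to $\Omega\NS^2\times\Omega^4\NS^2$.
\end{corollary}

\subsection{Legendrian links and convex disks}

Let $\mathcal L(K,\xi)\subseteq F\mathcal L(K,\xi)$ be the spaces of Legendrian and formal Legendrian embeddings of smooth type $K$.

\begin{corollary}\label{cor:leg}
Let $\xi$ be a contact structure with torsion Euler class and $h(\xi)>C(M,K)$. Then $\mathcal L(K,\xi)\hookrightarrow F\mathcal L(K,\xi)$ is a weak homotopy equivalence.
\end{corollary}

No looseness is assumed. In particular, Conjecture 1.13 of \cite{FFPS}, which concerns Legendrians contained in a Darboux ball, holds in this range. So does their Conjecture 1.12:

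\begin{corollary}\label{cor:disks}
Let $\xi$ have torsion Euler class and $h(\xi)>C(M,\mathrm{unknot})$. Let $\D^2\subseteq(M,\xi)$ be a convex disk with Legendrian boundary and characteristic foliation $\mathcal F$. Suppose that $\mathcal F$ is tight or that $\tb(\partial\D^2)+|\rot(\partial\D^2)|>-1$. Then, relative to the boundary, the space of $\mathcal F$-embeddings is weakly equivalent to the space of formal $\mathcal F$-embeddings.
\end{corollary}

\subsection{Further questions}

Theorem \ref{thm:main} says nothing when $h\leq C$, and the example in \cite{Vo} shows that some restriction is needed. The two conjectures are proved here only in the stated range. Our argument does not give an explicit constant.

\begin{question}
What is the optimal value of $C(M)$? For rational homology spheres, is it related to the gradings of Floer homology?
\end{question}

\subsection{Outline}

Section \ref{sec:prelim} collects known results. Section \ref{sec:link} proves the positivity property, and Section \ref{sec:normal} turns it into an estimate for foliated triangles and squares. Section \ref{sec:skeleton} sets up the triangulation and the induction. Section \ref{sec:hopf} bounds the Hopf invariant. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and the corollaries in Section \ref{sec:apps}.

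\section{Preliminaries}\label{sec:prelim}

\subsection{Eliashberg's theorems}

\begin{theorem}[\cite{El89}]\label{thm:OT}
Let $A\subseteq M$ be compact with connected complement, and let $\Delta\subseteq M\setminus A$ be a disk. Fix a germ of contact structure along $A\cup\Delta$ for which $\Delta$ is overtwisted. Then $\CS(M,\rel A\cup\Delta)\hookrightarrow\FC(M,\rel A\cup\Delta)$ is a weak homotopy equivalence.
\end{theorem}

\begin{theorem}[\cite{El92}]\label{thm:ball}
Two tight contact structures on a ball that agree along the boundary are isotopic relative to the boundary.
\end{theorem}

\subsection{Convex surfaces and bypasses}

We use the following facts \cite{Gi91,Gi01,Ho}. Generic surfaces with a standard Legendrian boundary are convex. Every foliation divided by the dividing set $\Gamma$ can be realized by an isotopy inside an invariant neighborhood (Giroux flexibility). In particular, a multicurve transverse to $\Gamma$ can be made Legendrian if each component of its complement meets $\Gamma$. A convex surface other than a sphere has a tight neighborhood if and only if no closed component of $\Gamma$ bounds a disk (Giroux's criterion). Corners are rounded without mention.

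We also need three facts about bypasses. The first two are in \cite{Ho}, and the third is the bypass--bifurcation correspondence \cite{Gi00,BCHH}.
\begin{itemize}
\item[(B1)] On a convex disk with Legendrian boundary and disconnected dividing set, a boundary-parallel dividing arc gives a bypass, after an isotopy in an invariant neighborhood fixing the boundary.
\item[(B2)] Attaching a bypass to a convex surface adds a layer that is invariant except over a disk with three dividing arcs around the attaching arc. A curve containing the attaching arc is isotopic to one that meets the new dividing set in two fewer points.
\item[(B3)] Over this disk, the layer is foliated by disks, all but one of which are convex.
\end{itemize}

\section{Linking of tangency curves}\label{sec:link}

\subsection{Transports}

Let $D$ be a convex disk with Legendrian boundary and dividing set $\Gamma$, whose characteristic foliation is generic and directed by $X$. We assume that the singular points on $\partial D$ are elliptic and alternate in sign, and we call them \emph{nodes}. Foliations with arcs of singular points are tacitly perturbed into this form. The components of $D\setminus\Gamma=R_+\sqcup R_-$ are called \emph{regions}.

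Let $z_\pm$ be the sum of the singular points of sign $\pm$, weighted by their indices, where nodes have index $1$. The mass of $z_\pm$ in a region of that sign is the Euler characteristic of the region. A \emph{transport} is a real $1$-chain $\gamma_\pm$ in $R_\pm$, and its \emph{residue} is $\rho_\pm=z_\pm+\partial\gamma_\pm$.

A \emph{cross-cut} is an oriented embedded arc $\delta$ in a region, with ends on $\Gamma$ and tangent to $X$ there. The \emph{flux} of a transport across $\delta$ is the amount of the chain crossing $\delta$ from right to left, plus the number of counterclockwise turns of $X$ relative to the tangent of $\delta$. It does not change when $\delta$ is pushed across a singular point outside the residue. If a disk $E$ is cut out of a region by cross-cuts $\delta_1,\dots,\delta_l$, oriented as its boundary, the Poincar\'e--Hopf formula gives
\begin{equation}\label{eq:flux}
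\rho_\pm(E)=1-\frac l2+\sum_i\flux(\delta_i).
\end{equation}

If $\Gamma$ has no closed curves, we call its isotopy class a \emph{diagram}. A \emph{tip} is a node that is the only node of its region. A \emph{weighting} $\rho=(\rho_+,\rho_-)$ of a diagram is a non-negative function on the nodes with sum $1$ on each region. It is the residue of transports that are unique up to homology. By \eqref{eq:flux}, all their fluxes lie in $[-\frac12,\frac12]$.

\subsection{Cylinders}

A \emph{cylinder} is a contact manifold $B=D\times[0,1]\subseteq\R^3$ with convex ends. We require that it be invariant near the \emph{wall} $\partial D\times[0,1]$ and that the leaves $D\times\{\tau\}$ have Legendrian boundary. Let $T_\pm\subseteq B$ be the curve of singular points of sign $\pm$ of the leaves, oriented upwards at points of index $1$. Given transports $\gamma^0_\pm$ at the bottom and $\gamma^1_\pm$ at the top, put
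\[
Z_\pm=T_\pm+\gamma_\pm^1-\gamma_\pm^0,\qquad\text{so that}\qquad \partial Z_\pm=\Delta\rho_\pm:=\rho^1_\pm-\rho^0_\pm .
\]
Project to $D$. Let $N$ be the signed number of crossings at which $Z_-$ passes over $Z_+$, and $N^*$ the signed number at which $Z_+$ passes over $Z_-$. Let $\langle Z_+,Z_-\rangle$ be the intersection number of the projections, with signs as if $Z_-$ were always on top. Then
\begin{equation}\label{eq:star}
N-N^*=\langle Z_+,Z_-\rangle .
\end{equation}
For a stack of cylinders, numbered from the bottom and with matching transports,
\begin{equation}\label{eq:stack}
N=\sum_l N_l+\sum_{l<l'}\langle Z^l_+,Z^{l'}_-\rangle,\qquad
N^*=\sum_l N^*_l-\sum_{l>l'}\langle Z^l_+,Z^{l'}_-\rangle .
\end{equation}

Suppose that the residues lie on the nodes. Then $N$ and $N^*$ are linking numbers of $Z_+$ and $Z_-$, closed up outside $B$, and so they are invariant under homotopies of the plane field relative to $\partial B$. The pairing then depends only on the boundaries, and we write it as $\langle\Delta\rho_+,\Delta\rho_-\rangle$. It is bounded by the product of the $\ell^1$-norms, and it vanishes if the two supports lie in disjoint arcs of $\partial D$. A chain added at the bottom passes under everything, and one added at the top passes over everything. Hence, for weightings, $N$ depends only on $\rho_+^0$ and $\rho_-^1$, and
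\begin{equation}\label{eq:affine}
N(\rho^0_++x,\rho^1_-+y)=N(\rho^0_+,\rho^1_-)-\langle x,\Delta\rho_-\rangle+\langle\Delta\rho_+,y\rangle-\langle x,y\rangle .
\end{equation}

\begin{lemma}\label{lem:average}
If $N(\rho^0_++\sum\pm x_i,\ \rho^1_-+\sum\pm y_i)\geq c$ for all choices of signs, then
\[
N(\rho^0_+,\rho^1_-)\geq c+\sum_i|\langle x_i,y_i\rangle| .
\]
\end{lemma}
\begin{proof}
Change the sign of $y_i$ so that $\langle x_i,y_i\rangle\geq0$. Average \eqref{eq:affine} over $x=\sum\epsilon_ix_i$ and $y=\sum\epsilon_iy_i$, with $\epsilon_i=\pm1$.
\end{proof}

\subsection{Steps}

\begin{definition}
A cylinder is a \emph{step} if its ends have no closed dividing curves, and $N\geq0$ and $N^*\geq0$ for all weightings of its ends.
\end{definition}

The assertion about diagrams in the next lemma is standard; compare \cite{Ma}.

\begin{lemma}\label{lem:trivial}
A tight cylinder with the same diagram at both ends is a step, with $N=N^*=0$. Every convex disk in it that is isotopic to a leaf has the same diagram.
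\end{lemma}
\begin{proof}
By Giroux flexibility and Theorem \ref{thm:ball} we may take the structure to be invariant. Then $Z_\pm$ projects into $R_\pm$, and there are no crossings.

Let $\Gamma$ be the diagram of the ends and $\Gamma'$ that of the disk. Extend the cylinder invariantly so as to join the two dividing arcs adjacent to a node $v$. If $v$ is not a tip of $\Gamma$, the result is tight by Giroux's criterion, so $v$ is not a tip of $\Gamma'$. Thus a tip of $\Gamma'$ is a tip of both. Making the extension at a neighbor of this tip removes a common arc, and we conclude by induction on the number of arcs.
\end{proof}

\begin{lemma}[Thin slabs]\label{lem:thin}
Let $\xi$ be a contact structure near $D\times\{0\}\subseteq D\times\R$ that is as above near the wall. The leaf $D\times\{0\}$ need not be convex. For every small $\varepsilon>0$ there are convex disks $D^\pm\subseteq\{0<\pm\tau<O(\varepsilon)\}$, equal to $D\times\{\pm\varepsilon\}$ near the wall, with the following property. If they have no closed dividing curves, then the cylinder between them is a step.
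\end{lemma}
\begin{proof}
The form $\beta_\tau+u\,d\tau$ is contact when $u\,d\beta_\tau+\beta_\tau\wedge(du-\dot\beta_\tau)>0$. Let $\beta+u\,d\tau$ be a contact form for $\xi$ evaluated along $\tau=0$. Choose a collar of $\partial D$ in the invariant part, every point of which flows backwards to a positive node or forwards to a negative node without leaving the collar. Let $\psi\geq 0$ vanish exactly on this collar, and consider
\[
\alpha=\beta-\tau\psi\,{*\beta}+u\,d\tau .
\]
Along $\tau=0$ the contact condition reads $u\,d\beta+\beta\wedge du+\psi\,\beta\wedge{*\beta}>0$. It holds near the zeros of $\beta$ and in the invariant part, hence everywhere once $\psi$ is multiplied by a large constant. The linear path from $\alpha$ to the original form is contact near $\tau=0$. So Gray's argument identifies the two germs, by a diffeomorphism that is the identity on $D\times\{0\}$ and near the wall.

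Fix a small $\varepsilon$ and perturb $\beta$ slightly, away from the wall, so that the leaves $\tau=\pm\varepsilon$ are Morse--Smale. By Gray's theorem the perturbed slab still embeds near $D\times\{0\}$. Let $D^\pm$ be its ends.

The vector fields $X_\tau$ form a rotated family, in the sense of Duff \cite{Du}. They have the same zeros, so $T_\pm$ is vertical. At every other point outside the collar, $X_\varepsilon$ is obtained from $X_{-\varepsilon}$ by a clockwise rotation through an angle in $(0,\pi)$.

Assume that there are no closed dividing curves. Each positive region retracts onto a tree made of stable separatrices of positive saddles. To concentrate its residue at a node $v$, move every other source along a separatrix to the next saddle in the direction of $v$. Any weighting is a convex combination of such choices. Thus $\gamma_+$ can be taken to run along $X$, and likewise $\gamma_-$ along $-X$, with non-negative coefficients.

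The crossings counted by $N$ are those of $\gamma_-^1$, directed by $-X_\varepsilon$, over $-\gamma^0_+$, directed by $-X_{-\varepsilon}$. None lies in the collar, by its choice, and all the others are positive. The crossings counted by $N^*$ are those of arcs directed by $X_\varepsilon$ over arcs directed by $X_{-\varepsilon}$, and they are positive too.
\end{proof}

By (B3) and Lemmas \ref{lem:trivial} and \ref{lem:thin}, the non-invariant part of a bypass layer is a step.

\begin{lemma}\label{lem:local}
Suppose that a cylinder is invariant outside finitely many disjoint subcylinders, each of which is a step. Its ends may have closed dividing curves. Take transports whose residues lie in the invariant part, and whose fluxes across the boundaries of the subcylinders lie in $[-\frac12,\frac12]$. Then $N\geq 0$ and $N^*\geq0$.
\end{lemma}
\begin{proof}
In the invariant part $Z_\pm$ projects into $R_\pm$, so there are no crossings there. Let the transports enter each subdisk through its nodes. The restricted transports have residue $\frac12-\flux$ at each node, and by \eqref{eq:flux} these residues are weightings.
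\end{proof}

\section{Normal movies}\label{sec:normal}

Divide the nodes into three or four consecutive intervals $S_i$, possibly empty, called \emph{sides}. We then call $D$ a triangle or a square. A diagram is \emph{normal} if each of its tips is an end node of a side. A region of a normal diagram meets each side at most once, since there is a tip between any two of its nodes. A \emph{normal movie} is a stack of steps all of whose ends are normal.

\subsection{Loops}

If the two ends of a cylinder have the same diagram and the same weighting, then $N=N^*$ by \eqref{eq:star}. This number does not depend on the weighting, by \eqref{eq:affine}.

\begin{lemma}\label{lem:loop}
A normal movie with the same diagram at both ends has $N\geq0$.
\end{lemma}
\begin{proof}
If there are only two nodes, all the pairings in \eqref{eq:stack} vanish. Otherwise, after splitting sides, we may assume that there are four non-empty sides. We choose a weighting of each normal diagram.

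One of $S_1,S_2$ has a negative node at their common corner. By symmetry, suppose it is $S_1$. Give weight $1$ to every negative node of $S_1$. In any other negative region, put the weight at a node of $S_3\cup S_4$ if there is one. A remaining negative region has a single node, which must be the last node $q$ of $S_2$. So $\rho_-$ is independent of the diagram on the arc $S_1\cup S_2$, except perhaps at one end $q$, which has weight $1$ if it is a tip and $0$ otherwise. In the same way, choose $\rho_+$ independent of the diagram on $S_3\cup S_4$, except perhaps at one end $p$.

Unless $p$ and $q$ both exist and are adjacent, the differences $\Delta\rho_+$ and $\Delta\rho_-$ are supported in two fixed disjoint arcs. Then $N=\sum N_l\geq0$.

If $p$ and $q$ are adjacent, the pairing of such differences is $\langle x,y\rangle=\epsilon\, x(p)y(q)$ for a fixed sign $\epsilon$. Let $a_l,b_l\geq0$ be the weights of $p,q$ in the $l$-th diagram. Adjacent nodes are not both tips, so $a_lb_l=0$. Since the movie is closed, \eqref{eq:stack} becomes
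\[
N=\sum_l (N_l+\epsilon\, a_{l-1}b_l),\qquad N^*=\sum_l(N^*_l-\epsilon\, a_lb_{l-1}).
\]
In one of these two sums every term is non-negative.
\end{proof}

\subsection{The main estimate}

Consider a square, and label its sides so that
\[
m=\tfrac12\bigl(|S_1|+|S_3|-|S_2|-|S_4|\bigr)\geq0 .
\]
Number the nodes consecutively. A \emph{strip} is a region with two nodes. In a family of adjacent parallel strips, the mean of the two nodes is constant, and we call it the \emph{center} of the family.

A normal diagram has at most eight tips. Hence all but $O(1)$ of its regions are strips that belong to five families:
\begin{itemize}
\item for $i=1,\dots,4$, a family of $w_i$ strips around the $i$-th corner, with center $\sigma_i$;
\item a central family of $m+O(1)$ strips from $S_1$ to $S_3$, with center $\sigma_0$.
\end{itemize}
We call any dividing set with this description \emph{almost normal}. Between two such sets we have $\Delta\sigma_i=O(1)$ for $i\geq1$, and the $w_i$ change alternately by $\pm k+O(1)$, where $k=\Delta\sigma_0$ is the \emph{shear}. Centers of empty families are chosen so that this remains true. Counting the nodes on each side shows:
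\begin{equation}\label{eq:count}
\text{only $O(1)$ normal diagrams have a given value of one $w_i$.}
\end{equation}
A triangle has three corner families and $O(1)$ normal diagrams. For it we put $m=k=0$.

A weighting is \emph{balanced} if it equals $\frac12$ at the nodes of all these strips. Let $\bar N$ be the value of $N$ for balanced weightings. By \eqref{eq:affine} it is well defined up to $O(1)$, and by \eqref{eq:stack} it is additive up to $O(1)$ per cut.

\begin{proposition}\label{prop:movie}
Consider a normal movie whose total shear satisfies $|k|\leq m+O(1)$. With $w_i$ measured at the bottom,
\[
\bar N\ \geq\ \frac18\Bigl|\sum_{i\geq1} w_i\,\Delta\sigma_i\Bigr|+\frac18\,m|k|-O(1+|k|).
\]
This remains true if the two ends are only almost normal, provided that the first and last cylinders have $N\geq-O(1)$ for all weightings of the five families.
\end{proposition}
\begin{proof}
Deleting a closed loop of steps does not increase $N$, by Lemma \ref{lem:loop} and \eqref{eq:stack}. So we assume that the normal diagrams of the movie are distinct.

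For a cylinder whose ends both have $w$ strips at the $i$-th corner, let $x_i$ be $\frac12$ at the first node and $-\frac12$ at the second node of each positive strip among the first $w$ at the bottom. Define $y_i$ in the same way from the negative strips at the top. Apart from $O(1)$ exceptions, each of the former crosses $|\Delta\sigma_i|$ of the latter. Hence
\begin{equation}\label{eq:corner}
\langle x_i,y_i\rangle=\pm\tfrac18\,w\,\Delta\sigma_i+O(1),
\end{equation}
with the same sign at every corner.

\smallskip
\emph{Case 1: $m$ is larger than a constant $m_0$, or $D$ is a triangle.} Consider one step, of shear $k_l$. Define $x_0$ as above from the positive central strips at the bottom. Define $y_0$ from the negative strips at the top that cross them, all oriented so as to cross in the same direction. A bottom strip is crossed by exactly $|k_l|$ of them if both its nodes lie in the top central family. The other $O(1+|k_l|)$ bottom strips are crossed by $|k_l|+O(1)$ of them. Lemma \ref{lem:average}, applied to the five pairs $(x_i,y_i)$, gives
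\[
\bar N_l\geq\frac18\sum_{i\geq1}\min(w_i^{l-1},w_i^{l})\,|\Delta_l\sigma_i|+\frac18\,m|k_l|-O(1+|k_l|).
\]
Put $\kappa=\sum|k_l|\geq|k|$. Along the movie each $w_i$ varies by $O(1+\kappa)$, so there are $O(1+\kappa)$ steps by \eqref{eq:count}. Summing, we find a constant $c$ with
\[
\bar N\geq\frac18\sum_{i\geq1} w_i|\Delta\sigma_i|+\frac18\,m\kappa-c(1+\kappa).
\]
For $m>m_0=8c$ the right side increases with $\kappa$, so we may replace $\kappa$ by $|k|$. For a triangle the same argument applies with $\kappa=0$.

\smallskip
\emph{Case 2: $D$ is a square and $m\leq m_0$.} Here $k=O(1)$, although the intermediate shears may be large. Let $\chi=\frac12$ on $S_1\cup S_3$ and $\chi=-\frac12$ on $S_2\cup S_4$. Fix signs $\epsilon_\pm$ and put $r=\frac12+\epsilon_\pm\chi$ on the nodes of sign $\pm$. The function $r$ has sum $1$ on every corner strip. We claim that $N\geq-O(1)$ for weightings that equal $r$ on the corner strips. Since this holds for all four choices of signs, Lemma \ref{lem:average} and \eqref{eq:corner} then give the proposition.

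Fix a large $L$, and call a normal diagram \emph{deep} if every $w_i\geq L$. By \eqref{eq:count}, the number of steps with an end that is not deep is bounded in terms of $L$. So it suffices to prove the claim for movies of deep diagrams.

A deep diagram has exactly one tip at each corner, and we call the set of tips its \emph{type}. Besides the tips and the corner strips, it has either one region with four nodes, or two regions with three nodes and parallel strips between them. Counting nodes shows that the type determines which case occurs. In the second case it also determines two opposite sides $S,S'$ that all these central regions meet. In the first case it determines the sign of the central region, because the number of positive regions is constant along a movie.

Weight each deep diagram by $1$ at the tips, by $\frac12$ on the first $L$ strips of each corner, and by $r$ on the other corner strips. Weight a region with four nodes arbitrarily. On any other central region use $r$, except at its node in $S$ if it is positive, or in $S'$ if it is negative. That node receives the remaining weight, which is $0$ or $1$. The differences between these weightings have norms bounded independently of $L$.

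In a run of steps between diagrams of one type, either $\rho_+$ varies only in $S$ and $\rho_-$ only in $S'$, or one of them is constant. So the run has $N\geq0$ by \eqref{eq:stack}. A step that changes the type has $\Delta\sigma_i\neq0$ at some corner. Lemma \ref{lem:average} and \eqref{eq:corner}, applied to the first $L$ strips there, show that it has $N\geq L/8-O(1)$. Cut the movie into maximal runs and type-changing steps. Each cut costs $O(1)$ in \eqref{eq:stack}, independently of $L$. For large $L$ the gains exceed these costs, which proves the claim.
\end{proof}

\section{Contact structures near a $1$-skeleton}\label{sec:skeleton}

\subsection{The triangulation}

Take a triangulation of $M$ that contains $K$ in its $1$-skeleton, and pass to its barycentric subdivision. The link of a vertex is then a triangulated sphere with no separating triangle. By Whitney's theorem \cite{Wh} it has a Hamiltonian cycle.

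Let $U$ be a regular neighborhood of the $1$-skeleton, made of balls $B_v$ and tubes $U_e=\D^2\times[0,1]$. Put $A_e=\NS^1\times[0,1]\subseteq\partial U_e$, and call the segments $\{\mathrm{pt}\}\times[0,1]$ \emph{lines}. The link of $v$ is drawn on $\partial B_v$, with the end disks of the tubes as vertices. Pushing the Hamiltonian cycle slightly off its edges gives a circle $\Gamma_v\subseteq\partial B_v$ that crosses each end disk once.

Each triangle meets $\partial U$ in a curve. For each tetrahedron and each pair of its opposite edges, called \emph{diagonals}, there is a curve in $\partial U$ that follows the other four edges and bounds a square in the tetrahedron. We call all these the \emph{test curves}. We draw them using one line in $A_e$ for each triangle and each tetrahedron around $e$, together with arcs in the spheres $\partial B_v$ that miss $\Gamma_v$.

\subsection{Admissible structures}

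Consider a contact structure near $U$ such that:
\begin{itemize}
\item[(A1)] the balls $B_v$ are tight, and the end disks are convex with Legendrian boundary and one dividing arc;
\item[(A2)] $\partial U$ is convex, and its dividing set $\Gamma$ agrees with $\Gamma_v$ on $\partial B_v\cap\partial U$ and is transverse to the lines in each $A_e$.
\end{itemize}
The tubes may be overtwisted. Regard $U_e$ as a cylinder with two nodes. Its bottom is one end disk, and its top is the union of $A_e$ and the far end disk. Since the Euler class vanishes on $\partial U_e$, there are two possibilities for the dividing set of the top.
\begin{itemize}
\item \emph{Helical:} it is a single arc. We say that both signs are \emph{rooted}.
\item \emph{Meridional:} it is an arc together with a positive even number of nested circles. The regions of one sign are annuli and a disk containing a node, and we call this sign \emph{rooted}. The regions of the other sign are annuli and the innermost disk.
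\end{itemize}
A transport on the top is \emph{allowed} if its flux across every annulus lies in $[-\frac12,\frac12]$ and its residue is a single point. This point is the node for a rooted sign, and it lies in the far end disk otherwise. By \eqref{eq:flux}, all the fluxes of an allowed transport lie in $[-\frac12,\frac12]$.

If the sign $-$ is rooted, then $Z_-$ becomes a cycle after deleting the segment over the node. The number $N$ is then its linking number with $Z_+$, closed up outside $U_e$, and it does not depend on $\gamma_+$. The same holds for the sign $+$ and $N^*$.

\begin{definition}
The structure is \emph{admissible} if it satisfies (A1), (A2) and
\begin{itemize}
\item[(A3)] for every tube and all allowed transports, $N\geq0$ if the sign $-$ is rooted, and $N^*\geq0$ if the sign $+$ is rooted.
\end{itemize}
Its \emph{complexity} is the total number of points of $\Gamma$ on the lines used for the test curves.
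\end{definition}

By Lemma \ref{lem:trivial}, a tight helical tube satisfies (A3).

\begin{lemma}\label{lem:attach}
Attach to an admissible $U$ a non-empty collection of disjoint bypasses, along arcs in lines close to those of the test curves. Then either the new dividing set has a contractible component, or the result is isotopic to an admissible structure of smaller complexity.
\end{lemma}
\begin{proof}
Suppose that no component is contractible. Then the new dividing set in $A_e$ can be made transverse to the lines. This position minimizes its intersection with every line, so the complexity drops by (B2).

It remains to check (A3). By symmetry, assume that the sign $-$ is rooted for the new tube, and fix allowed transports on its top. The new tube is the old one with a layer on top. For allowed transports on the old top, let $Z_\pm$ be the chains in the old tube and $Z'_\pm$ those in the layer. Lemma \ref{lem:local} applies to the layer, so \eqref{eq:stack} gives
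\[
N_{\mathrm{new}}\geq N_{\mathrm{old}}+\langle Z_+,Z'_-\rangle .
\]

If the sign $+$ is rooted for the old tube, then $Z_+$ and $Z_-+Z'_-$ project to cycles in a disk, and their intersection number is zero. By \eqref{eq:star}, the right side equals $N_{\mathrm{old}}-\langle Z_+,Z_-\rangle=N^*_{\mathrm{old}}\geq0$.

Otherwise the old tube is meridional with the sign $-$ rooted, so $N_{\mathrm{old}}\geq0$ and $Z_-'$ projects to a cycle. Join the two ends of $Z_+$ by a path $\ell$ that follows a line missing the bypasses and crosses each dividing circle of the old top once. Then $\langle Z_+,Z'_-\rangle=\langle\ell,Z'_-\rangle$. The layer is invariant over $\ell$. Hence this number is, up to sign, the sum over the cross-cuts in $\ell\cap R_-$ of the new flux minus the old flux. There is one such cross-cut in each old negative annulus, and the new fluxes lie in $[-\frac12,\frac12]$. So we may choose the old transport to have the same fluxes, and the pairing vanishes.
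\end{proof}

\subsection{Blocks and markings}

Fix an admissible structure, and assume for now that every test curve meets $\Gamma$. Let $n_e$ be the number of points of $\Gamma$ on a line of $A_e$, which is well defined up to $O(1)$. In each tetrahedron form the three sums $n_e+n_{e'}$ over opposite edges, and \emph{choose as diagonals a pair that gives the middle sum}. By Giroux flexibility, thin annuli around the boundaries of the triangles and of the chosen squares are ruled by Legendrian curves.

Let $\xi$ be an extension to $M$, and fix an invariant collar of $\partial U$ outside $U$. Thicken each triangle to a \emph{block} $D\times[0,1]$ whose wall is the ruled annulus. Apart from a part of the collar, the rest of each tetrahedron is a block whose leaves are squares. Each end of a square block consists of two slightly shrunk ends of triangular blocks and a convex pair of pants in the collar. The nodes of a leaf are its points on $\Gamma$. They all lie on the tubes, which divides them into three or four sides.

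A \emph{slab} is a subset $D\times[a,b]$ of a block, with $0<a<b<1$. A \emph{marking} of the slab is an overtwisted disk in $D\times(a,b)$, or a bypass in $D\times(a,b)$ attached along an arc in a line.

\begin{definition}
The structure $\xi$ is \emph{reduced} if it has no infinite family of disjoint slabs with markings.
\end{definition}

\begin{lemma}\label{lem:reduced}
Let $\xi$ be reduced. After a small displacement of their ends, the blocks are cylinders satisfying the hypotheses of Proposition \ref{prop:movie}.
\end{lemma}
\begin{proof}
For each leaf $D\times\{\tau\}$ there is an $\varepsilon$ such that $D\times(\tau,\tau+\varepsilon)$ contains no marking. This set is tight, and by (B1) the convex disks in it that are close to leaves are normal. There are finitely many diagrams, so one of them occurs arbitrarily close to the given leaf. By Lemma \ref{lem:trivial} it is the only one, after shrinking $\varepsilon$. The same holds below the leaf.

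Cover $[0,1]$ by finitely many of the resulting intervals, and apply Lemma \ref{lem:thin} at their centers. The cylinders between consecutive steps are steps by Lemma \ref{lem:trivial}. At an end of a triangular block we also apply Lemma \ref{lem:thin}, and give the resulting step to the adjacent square block. The triangular blocks are now normal movies, and so are the square blocks without their first and last cylinders.

The bottom of a square block is made of two normal triangles. All but $O(1)$ of the dividing arcs on each of their sides continue in parallel across the pair of pants. So the bottom is almost normal, although it may have closed curves. Given weightings of its five families, choose weightings of the two triangles that induce the same fluxes along these strips, and that match across the diagonal except at $O(1)$ nodes near its ends. This is possible because the other nodes on the diagonal are not tips. The resulting transport has its residue on the nodes of the square, except for a bounded part in the pair of pants near the boundary of the square. Lemma \ref{lem:local} gives $N\geq0$ for the first cylinder. Moving the bounded part to the nodes, along arcs below the cylinder that cross $O(1)$ dividing curves, changes the crossing numbers by $O(1)$. The top is treated in the same way.

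Finally, let $P\geq P'$ be the sums $n_e+n_{e'}$ for the two pairs of opposite sides, and $P''$ the sum for the diagonals. Then $2m=P-P'+O(1)$. Each diagonal is crossed by the central family and two opposite corner families, which gives $2|k|=|P-P''|+O(1)$. Since $P''$ is the middle sum, $|k|\leq m+O(1)$.
\end{proof}

\section{Bounding the Hopf invariant}\label{sec:hopf}

\begin{theorem}\label{thm:bound}
There is a constant $C$, depending only on the triangulation and the framing, such that $h(\xi)\leq C$ for every contact structure $\xi$ with torsion Euler class that is admissible on $U$ and reduced.
\end{theorem}

We argue by contradiction, with a sequence $\xi_j$ such that $h(\xi_j)\to+\infty$. In this section $O(1)$ means bounded independently of $j$. The \emph{cylinders} are the tubes and the blocks. We shrink them slightly so that they are disjoint, and let $W$ be the closure of their complement.

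\subsection{A common model}

Each end of a triangular block carries three families of parallel dividing arcs and $O(1)$ other arcs. Pass to a subsequence along which the diagonals and the combinatorial patterns on all the triangles and annuli $A_e$ are constant. We may assume that the number of arcs in each family either is constant, or tends to infinity with constant parity. We also assume that each $n_e$, each $\Delta\sigma_i$, and each $m$ and $|k|$ is constant or tends to infinity. Discarding initial terms makes the growing families as wide as we like for $\xi_1$.

Draw each growing family in a fixed band, ruled by arcs transverse to the dividing set and parallel to the sides. Rule the middle part of each growing annulus $A_e$ by lines. By Giroux flexibility, after an isotopy of $\xi_j$, these rulings are its characteristic foliations, and the foliations are independent of $j$ elsewhere. By Theorem \ref{thm:ball} we may take $\xi_j=\xi_1$ on the balls $B_v$.

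We obtain a line field $V$ on an open subset of $W$ that is tangent to every $\xi_j$, and to the leaves along the boundary of each cylinder. Moreover $\xi_j=\xi_1$ on $W$ outside a fixed compact subset of the domain of $V$.

Fix a metric that is Euclidean on each cylinder $B$. Let $\nu$ be the vertical unit vector field of $B$, and $g_j$ the unit normal of $\xi_j$. Where $V$ is defined on $\partial B$, write
\[
g_j=\cos\theta_j\,\nu+\sin\theta_j\,V\times\nu,\qquad\text{and put}\qquad
\Xi_B=\frac1{16\pi^2}\int_{\partial B}d\theta_j\wedge d\theta_1 .
\]
The integrand does not depend on the local orientation of $V$.

Close up the chains $Z_\pm$ of $(B,\xi_j)$ using transports that have zero flux across the arcs tangent to $V$, and arcs outside $B$ that are independent of $j$. Let $\lk_B$ be the linking number of the resulting cycles. For a block, zero flux means weight $\frac12$, so $\lk_B=\bar N+O(1)$.

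\subsection{Localization}

\begin{proposition}\label{prop:formula}
$h(\xi_j)=\sum_B(\Xi_B-\lk_B)+O(1)$.
\end{proposition}
\begin{proof}
Let $\nabla$ be a metric connection on $TM$ with curvature $R$. Let $a$ be a primitive of the curvature form of the induced connection on a plane field $\xi=g^\perp$ with torsion Euler class. Then
\begin{equation}\label{eq:CS}
16\pi^2h(\xi)=\int_M\bigl(a\wedge da+\langle\nabla g\wedge Rg\rangle\bigr)+c(\nabla),
\end{equation}
where $c(\nabla)$ does not depend on $\xi$. For the flat connection of the framing this is the definition of $h$. In a local frame with third vector $g$, and with $a$ the connection form of $\xi$, the integrand is the Chern--Simons form of $\nabla$. The usual variation formula therefore shows that the derivative of the integral with respect to $\nabla$ is independent of $\xi$. This proves \eqref{eq:CS}.

Insert two product collars between $W$ and each cylinder $B$, and extend $g_j$, $V$ and $\nu$ constantly across them. We choose $\nabla$ as follows. On $B$ it is the Euclidean connection. Outside the cylinders only the domain of $V$ matters, since $g_j=g_1$ elsewhere. There, let $\nabla^0$ be the connection for which $V$ and $\nu$ are parallel.
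\begin{itemize}
\item On the inner collar $\nabla=\nabla^0+\eta\,\nu\times$, where the $1$-form $\eta$ interpolates from the Euclidean connection to $\nabla^0$.
\item On the outer collar $\nabla=\nabla^0-\lambda\,d\theta_1\,V\times$, where $\lambda$ increases outwards from $0$ to $1$.
\item On $W$, the fields $V$ and $g_1$ are parallel.
\end{itemize}
Outside the cylinders take $a_j=a_1+\langle\nabla V,(g_j-g_1)\times V\rangle$, and extend it as a primitive over each cylinder.

On $W$ the integrand of \eqref{eq:CS} is independent of $j$. On the outer collar it equals $d\lambda\wedge d\theta_j\wedge d\theta_1$, which contributes $16\pi^2\,\Xi_B$. On the inner collar $a_j=\cos\theta_j\,\eta+b$ for a fixed closed form $b$. The integrand there is $\eta\wedge d\eta+b\wedge d(\cos\theta_j\,\eta)$, whose integral is bounded by Stokes' theorem. It remains to show that
\[
\int_BA\wedge dA=-\lk_B+O(1),
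\]
where $A=-a_j/4\pi$ is a primitive of $g_j^*\omega$ that is bounded on $\partial B$.

Let $\omega_\pm$ be rotationally symmetric forms of area $1$, supported near the poles $\pm\nu$. Write $\omega_\pm-\omega=d(f_\pm\,d\phi)$, where $\phi$ is the longitude and $f_\pm$ is a function of the latitude. Put $A_\pm=A+g_j^*(f_\pm\,d\phi)$. Where $V$ is defined, the longitude of $g_j$ is independent of $j$ modulo $\pi$. So $A_\pm$ is bounded on $\partial B$, and Stokes' theorem gives
\[
\int_BA\wedge dA=\int_BA_+\wedge dA_-+O(1).
\]
On the same part of $\partial B$ we have $g_j^*\omega_\pm=d(F_\pm(\theta_j)\,d\phi)$, with $F_\pm$ supported near the corresponding pole. Use these primitives, and data independent of $j$ elsewhere, to extend $g_j^*\omega_\pm$ to closed forms on $\R^3$ with disjoint compact supports. Outside $B$, the extensions of $A_\pm$ differ from those for $j=1$ by bounded multiples of $d\phi$. Hence the last integral is the linking number of the two closed forms, up to $O(1)$.

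These forms are dual to closings of $Z_+$ and of $-Z_-$. The sign appears because the vertical projection of $\NS^2$ reverses orientation at the south pole. The closings have zero flux across the arcs tangent to $V$. Indeed, after a local rotation of the frame about $\nu$ the longitude is constant, the primitive vanishes, and $\omega_\pm$ gives equal mass to the two sides of the great circle traced by $g_j$. So the linking number is $-\lk_B+O(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bound}}

We show that $\Xi_B-\lk_B$ is bounded above for each cylinder. Together with Proposition \ref{prop:formula}, this contradicts $h(\xi_j)\to+\infty$.

Let $c_j=\{g_j=-g_1\}\subseteq\partial B$. We may take it transverse to $V$, with one arc in each band for each pair of dividing arcs that $\xi_j$ has in addition to those of $\xi_1$. Since $d\theta_j\wedge d\theta_1=d(\theta_j-\theta_1)\wedge d\theta_1$, the number $\Xi_B$ is $\frac14$ of the total number of turns of $\theta_1$ along $c_j$, oriented as a level set of $\theta_j-\theta_1$.

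\smallskip
\emph{Meridional tubes.} The curves of $c_j$ are meridians, along which $\theta_1$ does not turn. So $\Xi_B=0$. The transports with zero flux across the annuli are allowed, so $\lk_B\geq0$ by (A3).

\smallskip
\emph{Helical tubes.} Suppose that the dividing curves make $n$ left-handed turns. In coordinates $(\varphi,z)$ on $A_e$ we have $\theta_j=-2\pi nz-\varphi$ up to homotopy, and $d\varphi\wedge dz$ is the boundary orientation. Hence $\Xi_B=-n/4+O(1)$.

Let $\zeta_\pm$ be the loop that follows the region $R_\pm$ from the node to the far end disk and returns outside the tube. The cycles with zero flux are obtained from the cycles in (A3) by adding $\frac12\zeta_\pm$. The loops $\zeta_\pm$ can be pushed off the ball $U_e$, so they do not link the cycles inside it, and $\lk(\zeta_+,\zeta_-)=-n+O(1)$. Thus $\lk_B=N-n/4+O(1)$. For right-handed turns both terms $n/4$ change sign. In either case $\Xi_B-\lk_B=-N+O(1)$, which is bounded above by (A3).

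\smallskip
\emph{Blocks.} For a square block, $c_j$ is a normal multicurve on the boundary of the tetrahedron. It consists of $\frac12w_i+O(1+|k|)$ curves around the $i$-th corner, for each $i$, and a remainder with $O(1+m)$ arcs. A curve around the $i$-th corner can be homotoped so that it follows a dividing arc of $\xi_1$ at the bottom, goes vertically along the wall, and crosses $2|\Delta\sigma_i|$ dividing arcs at the top. So $\theta_1$ makes $\pm\Delta\sigma_i$ turns along it, with the same sign at every corner.

If $k$ is constant, the remainder consists of $\frac12m+O(1)$ curves that follow the central family at both ends. Along each of them $\theta_1$ makes $\pm k$ turns. Therefore
\[
|\Xi_B|\leq\frac18\Bigl|\sum_{i\geq1}w_i\,\Delta\sigma_i\Bigr|+\frac18\,m|k|+O(1).
\]
The same holds for a triangular block, where there is no remainder.

If $|k|\to\infty$, we use only that the fixed function $\theta_1$ varies by $O(1)$ along each arc of the remainder. Since $|k|\leq m+O(1)$, this gives
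\[
|\Xi_B|\leq\frac18\Bigl|\sum_{i\geq1}w_i\,\Delta\sigma_i\Bigr|+O(m),
\]
and $\frac18m|k|$ eventually exceeds any term that is $O(m)$.

In both cases, Lemma \ref{lem:reduced} and Proposition \ref{prop:movie} give $\lk_B\geq|\Xi_B|-O(1)$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $C$ be the constant of Theorem \ref{thm:bound}. Surjectivity on path components always follows from Theorem \ref{thm:OT}. So we consider families of plane fields $\xi_s$, $s\in\D^{d+1}$, that are contact for $s\in\NS^d$, and we must deform them into contact structures.

\subsection{The induction}

\begin{proposition}\label{prop:relU}
For every admissible structure on $U$, the inclusion
\[
\CS_{>C}(M,\rel U)\hookrightarrow\FC_{>C}(M,\rel U)
\]
is a weak homotopy equivalence.
\end{proposition}
\begin{proof}
We argue by induction on the complexity. Assume first that all the test curves meet $\Gamma$. By Theorem \ref{thm:bound}, no $\xi_s$ with $s\in\NS^d$ is reduced. So each of them has $d+1$ disjoint slabs with markings. By Gray's theorem these markings persist, together with their germs, for nearby parameters. Order the blocks, so that disjoint slabs are linearly ordered. For a fine triangulation of $\NS^d$, each vertex $v$ then has disjoint slabs
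\[
I_0(v)<\dots<I_d(v)
\]
with markings defined over the closed star of $v$.

For a simplex $\sigma$ of dimension $i$, let $I(\sigma)$ be the slab with the lowest upper end among the $I_{d-i}(v)$, $v\in\sigma$. Suppose that $\sigma\subsetneq\sigma'$ and $I(\sigma)=I_{d-i}(v)$. The upper end of $I(\sigma')$ is no higher than that of $I_{d-\dim\sigma'}(v)$, so $I(\sigma')<I(\sigma)$. Thus the slabs of a chain of simplices are disjoint.

Decompose $\NS^d$ into the cells dual to the barycentric subdivision, which are indexed by such chains. Over each cell we obtain a non-empty set of disjoint markings, and this set only grows when we pass to a face of the cell.

Choose a small ball in the common collar of $\partial U$, disjoint from the blocks. Let $\xi_{s,u}$, $(s,u)\in\NS^d\times[0,1]$, be a homotopy of plane fields, supported in this ball, from $\xi_s$ to contact structures with a fixed overtwisted disk. We deform it into a homotopy of contact structures, relative to $u=0,1$. We do this one cell at a time, in order of increasing dimension, and over each cell we keep it equal to $\xi_s$ near $U$ and near the markings of that cell.

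Over a cell $E$, isotopy extension lets us assume that the markings and their germs are independent of $s$. The family on $E\times[0,1]$ is then constant near $U$ and the markings, and it is contact over $\partial(E\times[0,1])$. If one of the markings is an overtwisted disk, Theorem \ref{thm:OT} applies. Otherwise, attach the bypasses to $U$ inside the region where the family is constant. If the new dividing set has a contractible component, its collar is overtwisted, and Theorem \ref{thm:OT} applies again. If not, Lemma \ref{lem:attach} and the induction hypothesis apply.

The original family is therefore homotopic, through families that are contact over $\NS^d$, to one with a fixed overtwisted disk. Theorem \ref{thm:OT} finishes this case.

Finally, suppose that a test curve misses $\Gamma$. It is non-separating in $\partial U$, since it represents a non-zero cycle of the $1$-skeleton. So it can be made Legendrian, with $\tb=0$. Its parallel copies in the collar bound disjoint disks, whose neighborhoods are overtwisted for every $\xi_s$ by the Bennequin--Eliashberg inequality \cite{El92}. The argument above applies with these neighborhoods in place of the slabs, and it needs no induction. This is the situation of \cite{Fe}.
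\end{proof}

\subsection{Legendrian skeleta in families}

The next lemma is a parametric form of the zigzag approximation of Fuchs and Tabachnikov \cite{FT}.

\begin{lemma}\label{lem:zigzag}
Let $\gamma_s$, $s\in\D^{d+1}$, be embedded arcs that are nowhere orthogonal to contact structures $\xi_s$ and are Legendrian near their ends. Then the family can be $C^0$-approximated by a family of embedded Legendrian arcs, each smoothly isotopic to $\gamma_s$ in a thin tube and equal to it near the ends.
\end{lemma}
\begin{proof}
There is a Legendrian vector field transverse to $\gamma_s$. Taking it as $\partial_y$, we find coordinates, depending on $s$, in which $\xi_s=\ker(dz-y\,dx)$ and $\gamma_s(x)=(x,0,z_s(x))$.

For $p$ in a compact interval that contains all the values of $z_s'$, choose a smooth family of fronts $\Lambda_p$ with small slopes and no crossings, invariant under $(x,z)\mapsto(x+1,z+p)$. One ascending and one descending zigzag per period suffice: we stretch the first when $p>0$ and the second when $p<0$. We take $\Lambda_0$ to be the $x$-axis outside a short interval in each period. Parametrize the Legendrian lift by $x=t+\tilde x(t,p)$ and $y=\tilde y(t,p)$, with $\tilde x,\tilde y$ periodic in $t$. For large $n$ put
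\[
x=t+\tfrac1n\,\tilde x(nt,z_s'(t)),\qquad y=\tilde y(nt,z'_s(t)),\qquad z=\int y\,dx=z_s(t)+O(1/n).
\]
Two points with the same $x$ have parameters at distance $O(1/n)$. On such intervals the curve converges, after rescaling $(x,z)$ by $n$, to a piece of some $\Lambda_p$. So it is embedded for large $n$. Near the ends $z_s'=0$, so we can stop the zigzags there and correct the error in $z$ by a $C^1$-small change of $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take a family $\xi_s$ in $\FC_{>C}(M,\rel K)$ that is contact over $\NS^d$. By Gromov's $h$-principle for contact structures on open manifolds \cite{EM}, we may assume that every $\xi_s$ is contact on a fixed neighborhood of the $1$-skeleton.

After a family of isotopies fixed near $K$, we have $\xi_s=\ker(dz+r^2d\varphi)$ in a chart at each vertex. If the vertex is on $K$, we choose the chart so that $K$ is a line in $\{z=0\}$. Move the triangulation, preserving $K$, so that near each vertex the cone on the Hamiltonian cycle is the plane $\{z=0\}$ and the edges are rays. Make the remaining edges Legendrian for $\xi_0$.

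For a large integer $J$, an arc that is Legendrian for $\xi_{(l-1)s/J}$ is nowhere orthogonal to $\xi_{ls/J}$. Apply Lemma \ref{lem:zigzag} to the edges outside $K$, for $l=1,\dots,J$. This gives a family of embedded graphs $G_s$, Legendrian for $\xi_s$, constant near $K$ and the vertices, and isotopic to the $1$-skeleton.

The parameter space is a disk. So isotopy extension and the Legendrian neighborhood theorem give a family of diffeomorphisms, isotopic to the identity relative to a neighborhood of $K$, after which $\xi_s$ is constant near $G_0$. A standard neighborhood of $G_0$ is made of tight balls and tight helical tubes, so it is isotopic to an admissible structure on $U$. Proposition \ref{prop:relU} completes the proof.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Proof of Corollary \ref{cor:cont}}

By Gray's theorem, $\Cont(M,\xi)$ is the homotopy fiber of the orbit map $\Diff^+(M)\to\CS(M)$. Likewise, $\FCont(M,\xi)$ is the homotopy fiber of $\Diff^+(M)\to\FC(M)$. The first assertion follows from Theorem \ref{thm:main}.

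Consider the space of pairs formed by an element of $\CS_{>C}(M)$ and an overtwisted disk embedding for it. It fibers over $\Emb(\D^2,M)$, which is equivalent to the oriented frame bundle of $M$. Theorem \ref{thm:OT}, applied to the fibers, shows that it is weakly equivalent to the space of pairs formed by an element of $\FC_{>C}(M)$ and an oriented frame of it at a point. These two spaces fiber over $\CS_{>C}(M)$ and $\FC_{>C}(M)$, which are weakly equivalent. Comparing the fibers over $\xi$ gives the second assertion. \qed

\subsection{Proof of Corollary \ref{cor:hyp}}

By Gabai's theorem \cite{Ga}, the identity component of $\Diff(M)$ is contractible. So the group is weakly equivalent to $\Omega\CS(M)\simeq\Omega\Maps(M,\NS^2)$, with loops based at $\xi$. Since $H^1(M)=H^2(M)=0$, the Hopf fibration gives
\[
\Maps(M,\NS^2)\simeq\Maps(M,\NS^3)/\NS^1\simeq\NS^2\times\Maps_*(M,\NS^3).
\]
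The suspension of $M$ is homotopy equivalent to $\NS^4$. Hence $\Omega\Maps_*(M,\NS^3)\simeq\Omega^4\NS^3\simeq\Omega^4\NS^2$. \qed

\subsection{Proof of Corollary \ref{cor:leg}}

Let $F\mathcal P$ be the space of pairs $(\eta,\lambda)$, where $\eta\in\FC_{>C}(M)$ and $\lambda$ is an embedding of type $K$ tangent to $\eta$. Let $\mathcal P\subseteq F\mathcal P$ be the subspace where $\eta$ is contact. Both spaces fiber over the space of pairs $(\lambda,\eta|_\lambda)$. The contact germs along $\lambda$ with a given restriction to $\lambda$ form a weakly contractible space, because the contact condition is convex in the normal derivatives of a defining form. So the inclusion of fibers is equivalent to the inclusion in Theorem \ref{thm:main}, and $\mathcal P\simeq F\mathcal P$.

Now project to $\CS_{>C}(M)\simeq\FC_{>C}(M)$. By Gray's theorem, the homotopy fiber of $\mathcal P$ over $\xi$ is $\mathcal L(K,\xi)$. That of $F\mathcal P$ is equivalent to the space of embeddings $\lambda$ together with a path of plane fields along $\lambda$, from one tangent to $\lambda$ to $\xi$. Rotating the tangent vector instead of the plane identifies this space with $F\mathcal L(K,\xi)$. \qed

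\subsection{Proof of Corollary \ref{cor:disks}}

If $\tb+|\rot|>-1$, the statement is proved in \cite{Fe}. If $\mathcal F$ is tight, then by \cite[Section 6.3]{FFPS} the inclusion of $\mathcal F$-embeddings into formal ones is equivalent to the map on loop spaces induced by the inclusion of long Legendrian unknots into formal ones. These spaces of long unknots are the fibers of the evaluation maps from $\mathcal L(K,\xi)$ and $F\mathcal L(K,\xi)$ to $\CFr(M,\xi)$, where $K$ is the unknot. The result follows from Corollary \ref{cor:leg}. \qed

\end{document}
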